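\documentclass[leqno,10pt]{amsart}
\usepackage{geometry,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E_\e}
\newcommand{\K}{\mathcal K}
\newcommand{\U}{\mathcal U}
\newcommand{\V}{\mathbb V}
\newcommand{\su}{\mathsf u}
\DeclareMathOperator{\Tr}{Tr}

\title[The linear Boltzmann equation for a power-law attraction]{Long time validity of the linear Boltzmann equation without cutoff for a planar gas with an untruncated power-law attraction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We consider $N$ hard disks of diameter $1/N$ on the two-dimensional torus, attracting each other through the potential $-\beta r^{-s}$ with $s$ large and fixed. The potential is not truncated and the dynamics has no noise. We prove that, at equilibrium and for all times, the trajectories converge to independent copies of the Markov process of the linear Boltzmann equation without angular cutoff. Earlier derivations for an interacting gas required either a truncation or a decay much faster than exponential. The proof uses no expansion in collision trees. Molecular chaos is deduced from the convexity of the action, by shadowing and a comparison of volumes.
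\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
The Boltzmann equation is expected to describe $N$ particles interacting through a potential $\mathcal V(\cdot/\e)$ in the Boltzmann--Grad limit $N\e^{d-1}=1$. Forces between molecules decay like a power of the distance. For such forces the collision kernel is not integrable at small angles, and the equation is said to be without cutoff.

The rigorous theory deals almost entirely with potentials of finite range. Short times were treated by Lanford \cite{La} and King \cite{Ki}, see also \cite{GST,PSS}. Deng, Hani and Ma \cite{DHM} reached long times for hard spheres, and \cite{DJW,OAI} extend this to other potentials of finite range. At equilibrium long times were reached earlier, for a tagged particle in \cite{BLLS,BGS} and for the covariance of the fluctuation field in \cite{BGSS}. Le Bihan \cite{LB1} removed billiard theory from the last proof, in order to open the way to other potentials.

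Two routes to an equation without cutoff are known. The first truncates a power law at a distance which diverges in microscopic units. It was followed in \cite{DP} for the Lorentz gas, and in \cite{LB2} for the fluctuations of an interacting gas, with a range $o((\log\log N)^{1/6})$. The second keeps the whole potential and assumes a very fast decay. Ayi \cite{Ay}, whose work is the closest to ours, follows a tagged particle in an equilibrium gas with a potential of triple exponential decay. A super-exponential decay is assumed in \cite{ET}, where the background particles do not interact. We know of no derivation of a Boltzmann equation, linear or not, in the Boltzmann--Grad limit of a Newtonian gas whose particles all interact through an untruncated power law. The problem is discussed in \cite[Section 15.2]{GST} and \cite{LB2}.

We give such a derivation, for tagged particles in a planar gas with an attractive tail.

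\subsection{Definition of the system}
We place $N$ particles $z_i=(x_i,v_i)$ on the torus $\Lambda=\R^2/\mathbb Z^2$ and set $\e=1/N$. For fixed $\beta>0$ and $s>2$, the interaction is the Sutherland potential
\[
\mathcal V(r)=+\infty\ \text{ if }r<1,\qquad \mathcal V(r)=-\beta r^{-s}\ \text{ if }r\ge1,
\]
and the Hamiltonian is
\[
\mathcal H=\frac12\sum_i|v_i|^2+\sum_{i<j}\sum_{n\in\mathbb Z^2}\mathcal V\Big(\frac{|x_i-x_j+n|}{\e}\Big).
\]
The particles follow Newton's equations and reflect elastically at each \emph{contact} $|x_i-x_j|=\e$. The flow is defined almost everywhere (see \cite{Al}). The initial data have the invariant law $\mathbb P_\e=\mathcal Z^{-1}e^{-\mathcal H}dz_1\cdots dz_N$, with expectation $\E$. We write $M(v)=(2\pi)^{-1}e^{-|v|^2/2}$.

\subsection{Convergence to the linear Boltzmann equation}
For two incoming particles $(x,v)$ and $(x_*,v_*)$, let $w=|v-v_*|$ and $e=(v-v_*)/w$, and let $b=(x-x_*)\cdot e^\perp/\e$ be the signed impact parameter. The scattering rotates $v-v_*$ by an angle $\theta(w,b)$, given by \eqref{theta}. With $\mathsf R_\theta$ this rotation, the linear Boltzmann operator is
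\[
\mathcal L\phi(v)=\int_{\R^2}\int_{\R}\big(\phi(v')-\phi(v)\big)\,|v-v_*|\,M(v_*)\,db\,dv_*,\qquad v'=\frac{v+v_*}2+\mathsf R_\theta\frac{v-v_*}2 .
\]
The integral in $b$ runs over the whole line, so the collision rate is infinite. Let $\mathsf z(t)=(\mathsf x(t),\mathsf v(t))$ be the Markov process with generator $v\cdot\nabla_x+\mathcal L$ and initial law $M(v)\,dx\,dv$.

\begin{theorem}\label{main}
There is an absolute constant $s_0$ such that the following holds for all $s\ge s_0$ and $\beta>0$. For all times $t_1,\dots,t_n\ge0$ and every bounded continuous function $\mathsf g$,
\[
\frac1N\sum_{i=1}^N\mathsf g\big(z_i(t_1),\dots,z_i(t_n)\big)\underset{\e\to0}{\longrightarrow}\mathbb E\,\mathsf g\big(\mathsf z(t_1),\dots,\mathsf z(t_n)\big)\qquad\text{in probability.}
\]
\end{theorem}

By exchangeability, any fixed number of particles converge in finite-dimensional distributions to independent copies of $\mathsf z$. If the initial law is $f_0(z_1)\mathbb P_\e$, with $f_0$ bounded and continuous, then the law of $z_1(t)$ converges weakly for every $t\geq0$ to $f(t)M$, where
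\[
\partial_tf+v\cdot\nabla_xf=\mathcal Lf,\qquad f(0)=f_0 .
\]

\begin{remark}
The dimension and the sign of the tail are essential to the method. We make no attempt to lower $s_0$, and we obtain no rate. The theorem concerns tagged particles: it gives neither the covariance of the fluctuation field nor the nonlinear equation.
\end{remark}

\noindent\textbf{Notations.} We fix an integer time $T\ge3$, absolute constants $\delta_2\ll\delta_1\ll1$, and then $s_0\gg1/\delta_2$. We set
\[
h\asymp\e^{\delta_1},\quad R=\e^{-\delta_2},\quad b_*=\frac1\tau\asymp\e^{-\frac1{s+2}},\quad a=h^{1/3},\quad\eta=h^{1/12},\quad\V=|\log\e|,
\]
where $\sqrt h$ and $\tau$ are powers of $2$. The multiples of $h$ are the \emph{grid times}, and they cut $[0,T]$ into \emph{steps}.

Multiplicative constants may depend on $s,\beta,T$ and on test functions. A constant $C$ in an exponent is always absolute. We write $X\prec Y$ if $X\le R^CY$ for small $\e$. A quantity is \emph{negligible} if it is $O(R^{-s}\e^{-C})$. For the finitely many exponents that occur, the choice of constants ensures that $h^{-C}\le\e^{-1/100}$, $R^C\le h^{-1/100}$, $b_*^C\le R$, and that negligible quantities are $o(\e^C)$.

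\subsection{Strategy of the proof}
An encounter with large impact parameter $b$ changes the velocities by about $|b|^{-s}$. The derivative of this change with respect to the positions is about $\e^{-1}|b|^{-s-1}$, and a particle has such an encounter every $1/|b|$ units of time. Hence all encounters with $|b|\lesssim b_*$ amplify perturbations. One expects errors to grow exponentially in $b_*t$, so the trajectories cannot be compared with those of a truncated potential.

We use this instability as a tool. In the plane an attractive tail makes every distant encounter defocusing, and close encounters are so strong that their sign is irrelevant. The second variation of the action is therefore a positive quadratic form, similar to the energy of an electric network.

Suppose that just before each encounter $c$ we \emph{kick} one particle sideways, so that the impact parameter $b_c$ increases by $aW_c$. By positivity, every true trajectory is shadowed by a kicked one. The logarithm of the Jacobian of this correspondence is $-a\sum_c\partial W_c/\partial b_c$, plus terms which describe the response of the network. If the kicks depend only on the past, kicked trajectories are determined by their initial data. Their total mass is then at most one, so the Jacobian cannot be exponentially large. This bounds $\sum_c\partial W_c/\partial b_c$, and expresses that impact parameters are equidistributed given the past.

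For $|b|\ll b_*$ the response is small. For $|b|\asymp b_*$ it is not, and we cancel it against the response to kicks which depend on the future. For $|b|\gg b_*$ a static law of large numbers applies.

Triple collisions, bound pairs and other pathologies do occur, and they destroy positivity. We release the equations of motion around them. The cost is $\exp(R^CN\sqrt h)$, far below the scale $\exp(aN)$ of the Jacobian.

Several ideas come from hyperbolic dynamics. Planar attracting potentials are known to disperse like the billiards of \cite{Si}, see \cite{Kn,DL}. Jacobians are related to the Hessian of the action by Hill's formula \cite{BT}, and our first order computation is in the spirit of linear response \cite{Ru}. The comparison of past and future averages is a form of Hopf's argument \cite{Ho}. Section \ref{sec:path} is inspired by \cite{Ma,Yo}. As in \cite{BGS,BGSS,LB1}, a priori bounds come from the invariance of the Gibbs measure.

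Section \ref{sec:bin} studies two particles, and Section \ref{sec:cond} describes typical trajectories. Section \ref{sec:net} estimates the response. The kicks are treated in Section \ref{sec:kick} and the pathologies in Section \ref{sec:path}. Section \ref{sec:lim} proves molecular chaos and the theorem.

\section{Binary scattering}\label{sec:bin}
\subsection{The deflection angle}
In microscopic units, the distance $r$ between two isolated particles satisfies
\[
\dot r^2=w^2P(1/r),\qquad P(q)=1+\alpha q^s-b^2q^2,\qquad\alpha=4\beta/w^2 .
\]
Let $q_0$ be the first zero of $P$ in $[0,1]$. If there is none, there is a contact and we put $q_0=1$. Then
\begin{equation}\label{theta}
\theta=\pi-2\int_0^{q_0}\frac{b\,dq}{\sqrt P}\pmod{2\pi},\qquad d=\int_0^{q_0}\Big(\frac1{\sqrt P}-1\Big)\frac{dq}{q^2}-\frac1{q_0},
\end{equation}
where $(r+d+o(1))/w$ is the time needed to go from distance $r\gg1$ to the closest approach. We put $\mu=1$ if there is a contact, and $\mu=\alpha|b|^{-s}$ otherwise.

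We call $(w,b)$ \emph{regular} if $h\le w\le3\V$, $|b|\le2R$ and $|\min_{[0,1]}P|\ge h$. The estimates below persist when these thresholds are relaxed by a factor $2$.

\begin{lemma}\label{scat}
For fixed $w\in[h,3\V]$, the irregular $b\in[-2R,2R]$ have measure $O(hR)$. For regular $(w,b)$ the following hold.

(i) The quantity $d$ and the first two derivatives of $\theta$ and $d$ are $O(\mu h^{-C})$, and $|\partial_b\theta|\ge\mu h^C$.

(ii) With a contact, $\partial_b\theta\le-2(1+\alpha)^{-1/2}$. Without contact, $\partial_b\theta\ge c_s\mu/|b|$ for a constant $c_s>0$. For small $\mu$ we have $\theta=O(\mu)$ and $\partial_b\theta=c_s\mu|b|^{-1}(1+O(\mu))$.

(iii) We have $|\dot r|+r|\ddot r|\ge h^C$, and the time spent in $r\le R$ is $O(h^{-C})$. Either $|\dot r|\ge h^2$ throughout, or $r-1\gtrsim h$ throughout.
\end{lemma}
\begin{proof}
If $\min P\le1/2$, the minimizer has $b^2q^2\ge1/2$. So $\min P$ decreases in $|b|$ at rate at least $1/|b|$, which gives the first claim.

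With a contact, $P\ge h$ on $[0,1]$ and $\partial_b\theta=-2\int_0^1(1+\alpha q^s)P^{-3/2}dq$. All the statements follow from \eqref{theta}.

Without contact, put $x=|b|q$ and $y^2=x^2-\mu x^s$, so that $P=1-y^2$. Then $x=yX(\mu y^{s-2})$, where $X(z)^2=1+zX(z)^s$ and $X(0)=1$. By Lagrange inversion, the $n$-th Taylor coefficient of $X$ is $\frac1{2n}\binom{(ns-1)/2}{n-1}>0$. The radius of convergence is $\mu_0=\max_{x}(x^2-1)x^{-s}$, and $|X-1|\le\sqrt{s/(s-2)}-1$ on the disk of convergence. For $b>0$,
\[
\theta=\pi-2\int_0^1\frac{\partial_yx\,dy}{\sqrt{1-y^2}},\qquad\frac db=\int_0^1\Big(\frac1{\sqrt{1-y^2}}-1\Big)\frac{\partial_yx}{x^2}\,dy-\frac1{X(\mu)} .
\]
Both are analytic in $|\mu|<\mu_0$ and vanish at $0$, and $-\theta$ has positive coefficients. Since $P\ge-(\mu_0-\mu)x^s$, regularity gives $\mu_0-\mu\gtrsim h$. Cauchy's estimates then give (i) and (ii).

Up to the first zero $x_0$ we have $|\partial_xP|\ge2x(1-\mu/\mu_0)$. Beyond it $P\ge x_0^2-x^2$, so $b^2\ge x_0^2+h$. The time from $r=R$ to the closest approach is at most $(R+|d|+1)/w$. These three facts give (iii).
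\end{proof}

\subsection{Stability on short times}
A trajectory of at most three isolated particles, on a time interval of length at most $h$, is \emph{tame} if the following conditions hold.
\begin{itemize}
\item The speeds are at most $\e^{-1}$.
\item At most one pair at a time is within $\e^C$ of contact, and none is at the two ends of the interval. Such a pair has radial speed at least $\e^C$.
\item The linearized flow between any two times is $O(\e^{-C})$.
\end{itemize}

\begin{lemma}\label{stab}
(i) For two particles, the third condition follows from the first two if $|\dot r|+|\ddot r|\ge\e^C$.

(ii) Negligible external forces change a tame trajectory, and its contact times, negligibly.

(iii) Suppose that the world lines of the $N$ particles are cut into at most $\e^{-C}$ tame pieces, and that simultaneous pieces stay $R\e/2$ apart. Let $F$ send the initial states of the pieces to their final states, when all forces act and each particle is reset at the beginning of each of its pieces. On an $\e^C$-neighbourhood, $F$ is continuous, with one analytic expression for each order of the contacts and resets. Each expression is negligibly $C^1$-close to the map obtained by removing the forces between pieces.

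If the contact times are $\e^C$-separated from each other and from all resets, then $F$ is holomorphic and $O(\e^{-C})$ on a complex ball of radius $\e^C$.
\end{lemma}
\begin{proof}
(i) Let $\mathsf f=\ddot r$ be the radial force, including the centrifugal term. Write $(\delta r,\delta\dot r)=A(\dot r,\mathsf f)+A'(-\mathsf f,\dot r)$. The variations of energy and angular momentum are constant, and they determine $A'(\dot r^2+\mathsf f^2)$. So $A'$ is polynomially bounded in $1/\e$. The vector $(\dot r,\mathsf f)$ solves the linearized radial equation, also across contacts. Hence the derivative and the jumps of $A$ do not involve $A$, and they are polynomially bounded. There are polynomially many contacts. This bounds $A$, and the variation of the angle follows by integration.

(ii), (iii) Cut time at the resets, and further into polynomially many intervals on each of which every piece has at most one contact. The additional cuts are kept at polynomial distance from the contacts. On one interval the statements follow from the implicit function theorem, with radius $\e^C$ and second derivatives $O(\e^{-C})$. Indeed, the forces between pieces and those from periodic images are negligible together with their derivatives. Products of the linearized uncoupled maps are $O(\e^{-C})$. The discrete Duhamel formula then shows, by induction on the intervals, that the deviation is at most $\e^{-C}$ times the initial deviation, plus a negligible term. The quadratic remainders are absorbed if the initial deviation is a large enough power of $\e$. The same formula applies to derivatives and to complex data.
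\end{proof}

\subsection{Displacement of the endpoints}
Consider two isolated particles $i,j$ during one step, with regular $(w,b)$. Suppose that their closest approach occurs a time $t_-\ge h^2$ after the beginning and a time $t_+\ge h^2$ before the end. Let $e_-$ and $e_+$ be the incoming and outgoing directions of $v_i-v_j$. Put
\[
\kappa=\frac{w\,\partial_b\theta}\e,\qquad g=\frac{t_-t_+}h,\qquad\lambda=\frac\kappa{2(1+g\kappa)} .
\]
By Lemma \ref{scat}, either $\kappa>0$ or $g|\kappa|\gg1$. Thus
\begin{equation}\label{pos}
|1+g\kappa|\ge1,\qquad0<\lambda\le1/g .
\end{equation}
This positivity is the point where the dimension and the sign of the tail are essential. We call the scattering \emph{weak} if $\mu\le\e^{1/2}$. In that case
\begin{equation}\label{kappa}
\kappa\asymp b_*w^{-1}(b_*/|b|)^{s+1}.
\end{equation}

We move the initial and final positions by $\e u^-$ and $\e u^+$, with $u^\pm\in(\R^2)^2$. Let $O$ be the orthogonal map which fixes the centre of mass and rotates the relative position by $\theta$. In the weak case we take $O=\mathrm{Id}$ instead. Define
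\[
y_\pm=(u_i^\pm-u_j^\pm)\cdot e_\pm^\perp,\qquad\ell(u)=\frac{t_+y_-+t_-y_+}h,\qquad\sigma(u)=\frac{\ell(u)}{1+g\kappa},
\]
\begin{equation}\label{Qloc}
Q(u)=h^{-1}|u^+-Ou^-|^2+\lambda\,\ell(u)^2 .
\end{equation}

\begin{lemma}\label{disp}
For $|u|_\infty\le20\eta$ there is a tame trajectory with the displaced endpoints, depending smoothly on $u$. Let $b(u),\kappa(u)$ be its parameters, and let $\sigma_u,Q_u$ be the above forms with $\kappa(u)$ in place of $\kappa$.

(i) The end velocities move by $\e p^\pm(u)$. Up to $O(\e^{1/4})$, the differential of $(-p^-,p^+)$ is the symmetric matrix of $Q_u$, and the differential of $b(u)$ is $\sigma_u$.

(ii) The Jacobian of the final positions with respect to the initial velocities has modulus $h^4|1+g\kappa(u)|\,(1+O(\e^{1/4}))$.

(iii) Up to $O(\e^{1/4})$, the ratio $\kappa(u)/\kappa$ equals $(b(u)/b)^{-s-1}$ in the weak case and $1$ otherwise. In particular $Q_u=(1+O(\eta))Q$.

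(iv) The time of closest approach moves by $O(\e h^{-C})$. At times more than $\e^{3/4}$ away from it, the positions move by $O(\e)$.
\end{lemma}
\begin{proof}
Up to negligible errors in $C^1$, the relative positions at the two ends are $\e be_\pm^\perp\pm(wt_\pm-\e d)e_\pm$, and the relative velocities are $we_\pm$. For a variation of the parameters put
\[
\omega=\frac{\delta w}\e,\quad n_\pm=\frac{w\,\delta\arg e_\pm}\e,\quad\vartheta=\frac{w\,\delta t_-}\e,\quad\tilde b=\delta b+\e\omega\frac{\partial_w\theta}{\partial_b\theta}.
\]
Then $n_+-n_-=\kappa\tilde b$. By Lemma \ref{scat}(i), both $\tilde b-\delta b$ and $\delta d$ are $O(\e h^{-C})(|n_-|+|n_+|+|\omega|)$. With errors of this size, the transverse and longitudinal displacements are
\[
y_\pm=\tilde b\pm t_\pm n_\pm,\qquad l_\pm=\pm t_\pm\omega-\vartheta .
\]
In the unknowns $((1+g\kappa)\tilde b,n_-,\omega,\vartheta)$, this system and its inverse are $O(h^{-C})$. Up to $O(\e h^{-C})$ its solution is
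\[
(1+g\kappa)\tilde b=\ell,\qquad n_\pm=\frac{y_+-y_-\pm2\lambda t_\mp\ell}h,\qquad\omega=\frac{l_+-l_-}h .
\]
The relative motion has reduced mass $1/2$. Adding the free motion of the centre of mass gives (i) at $u=0$. In the unknowns $(\tilde b,n_-,\omega,\vartheta)$ the determinant is $\pm h^2(1+g\kappa)(1+O(\e h^{-C}))$. These unknowns are related to the initial relative state, divided by $\e$, by a unimodular triangular matrix. This gives (ii).

We now continue the solution along rays in $u$. The parameters $w,t_\pm,e_\pm$ move by $O(\e h^{-C})$. In the weak case $b$ moves by $O(\eta)$, and (iii) follows from Lemma \ref{scat}(ii). Otherwise $|\kappa|\ge\e^{-1/2}h^C$, so $b$ moves by $O(\e^{1/2}h^{-C})$, and (iii) follows from Lemma \ref{scat}(i). In both cases the parameters remain regular up to a factor $2$. So the continuation does not stop, the computation applies at each $u$, and the trajectory is tame by Lemmas \ref{scat}(iii) and \ref{stab}(i). Along each asymptote the displacement is affine in time, between $\e(l_\pm,y_\pm)$ and $\e(-\vartheta,\tilde b)$. This gives (iv).
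\end{proof}

\section{Conditioning}\label{sec:cond}
\subsection{Static estimates}
For fixed $k$, the $k$-particle marginal of $\mathbb P_\e$ is, uniformly,
\begin{equation}\label{marg}
(1+o(1))\,e^{-\mathcal V_k}M^{\otimes k}\le C_kM^{\otimes k},
\end{equation}
where $\mathcal V_k$ is the potential energy of these $k$ particles. Indeed, their interaction with the others is bounded below thanks to the hard core. Under the Gibbs law of the others it tends to $0$ in probability, since each of them is uniformly distributed and $N\e^2\to0$.

By stationarity, the mean number of crossings of a hypersurface per unit time is the integral of the density against the normal speed. We call this the flux formula. Applying it to contacts, and \eqref{marg} to the forces, gives
\begin{equation}\label{var}
\E|v_1(t)-v_1(t')|\le C|t-t'| .
\end{equation}

\subsection{Good and bad particles}
An \emph{encounter} of two particles is a maximal time interval on which they are closer than $R\e$. An endpoint of an encounter is \emph{spoiled} if, at that time, one of the following holds:
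\begin{itemize}
\item the two-body motion through the state of the pair is not a regular scattering;
\item the radial speed is less than $h^2$;
\item a third particle is within $\e^{7/10}$ of the pair;
\item a grid time is within $2h^2$.
\end{itemize}
An encounter with no spoiled endpoint is \emph{clean}. When speeds are at most $\V$, Lemmas \ref{scat} and \ref{stab} show that a clean encounter is a two-body scattering of duration $O(\e h^{-C})$, up to negligible errors.

A \emph{flight} of a particle is a maximal interval on which it has no encounter. A clean encounter is adjacent to four flights. It is \emph{isolated} if they are longer than $h$, and \emph{well isolated} if they are longer than $2\sqrt h$.

\begin{definition}
A couple (particle, step) is \emph{bad} if the particle has during this step an encounter which is not isolated. Otherwise it is \emph{good}. It is \emph{excluded} if the particle has during this step an encounter which is not well isolated. A \emph{run} is a maximal sequence of consecutive good steps of one particle.
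\end{definition}

In a good step, a particle either has no encounter, or belongs to a single pair as in Lemma \ref{disp}.

\begin{prop}\label{typ}
There is an event $\Upsilon_\e$, of probability tending to $1$, on which the following hold on $[0,T]$.

(i) All speeds are at most $\V$, there are $\prec N$ encounters, and there are $\prec N\sqrt h$ excluded couples.

(ii) The world lines of the bad couples can be cut into $\prec Nh$ \emph{bad pieces}, at grid times and multiples of $\e^{20}$. Together with the good steps, taken alone or in pairs, they satisfy all the hypotheses of Lemma \ref{stab}(iii), and simultaneous pieces stay $3R\e/4$ apart.
\end{prop}
\begin{proof}
We bound expectations on $[-1,T+1]$ and apply Markov's inequality with an extra factor $R$. The flux formula bounds the speeds. It gives $\prec N$ endpoints of encounters, of which $\prec N(h+\e^{2/5})$ are spoiled by Lemma \ref{scat}. So $\prec Nh$ encounters are not clean. By \eqref{marg}, the total duration of all encounters is $\prec1$.

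\emph{Short flights.} We claim that for $t\in\{h,2\sqrt h\}$ there are $\prec Nt$ flights of length at most $t$. Consider a flight of $i$, of length $l\le t$, from a clean encounter with $j$ to a clean encounter with $k$. Then $l\ge\e$. Its two \emph{neighbours} are the flight of $j$ which begins with it and the flight of $k$ which ends with it.

Suppose that both neighbours have length at least $2l/3$. Then $j\ne k$, since two particles in free flight move apart. During the middle third of the flight, $x_j-x_i$ and $x_k-x_i$ lie in tubes of area $\prec\e l$ determined by the velocities. For $l$ in a dyadic range, the mean number of such triples at a fixed time is $\prec Nl^2$. Hence there are on average $\prec Nl$ such flights, and $\prec Nt$ in all ranges together.

From any other flight we pass to a neighbour shorter by a factor $2/3$, and repeat. After $O(|\log\e|)$ moves we reach a flight already counted, or one adjacent to an encounter which is not clean. The neighbour relation is a graph of degree at most $2$, so each flight is reached from $O(|\log\e|)$ others. This proves the claim. It follows that $\prec Nh$ encounters are not isolated, $\prec Nh$ couples are bad, and $\prec N\sqrt h$ couples are excluded.

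\emph{Non-degeneracy.} A cluster is a connected component of the relation $|x_i-x_j|<R\e$. By \eqref{marg} and the flux formula, the following hold with probability tending to $1$.
\begin{itemize}
\item No cluster has four particles, since $N^4(R\e)^5\to0$.
\item Clusters of three particles last a total time $\prec\e$ and contain $\prec1$ contacts.
\item At most one pair at a time is within $\e^{10}$ of contact, and its radial speed is at least $\e$. There is no such pair at a grid time or at an endpoint of an encounter.
\end{itemize}
Moreover, $|\dot r|+|\mathsf f|\ge\e^{10}$ in every cluster of two particles, with $\mathsf f$ the two-body radial force in microscopic units. Otherwise $|\dot r|+|\mathsf f|\le2\e^{10}$ would hold during a time $\e^{12}$, whereas the mean total time spent in this set is $\prec\e^{15}$.

\emph{Cutting.} We cut the world line of a bad particle at grid times and whenever its cluster changes. We cut clusters of three particles further, away from contacts, into intervals of length at most $\e$ with at most one contact. We then round the cutting times. Pieces with one or three particles are tame by Gronwall's lemma. For two particles we argue by continuity in time. As long as the isolated motion satisfies the above bounds with halved constants, it is tame by Lemma \ref{stab}(i). It is then negligibly close to the true motion by Lemma \ref{stab}(ii), so the bounds persist.
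\end{proof}

From now on, expectations involving encounters are restricted to $\Upsilon_\e$. For an isolated encounter $c$, let $t_c$ be the beginning of its step. We read its velocities, its direction $e_c$ and its impact parameter $b_c$ from the states at time $t_c$. They differ negligibly from the asymptotic ones. By \eqref{marg} at grid times, the intensity of these parameters is at most
\begin{equation}\label{int}
CN\,|v-v_*|\,M(v)M(v_*)\,dv\,dv_*\,db .
\end{equation}
For a fixed $K\ge2$, let $\K$ be the set of well isolated encounters with $t_c\in[1,T-1)$ and $|b_c|\le Kb_*$. By Lemma \ref{scat}, $|\kappa_c|\ge1$ on $\K$.

\subsection{Predictability of encounters}
Let $\sqrt h\le\Delta\le\tau$ and $B\le b_*$ satisfy $\Delta B^{-s}\lesssim K\e b_*$. A time interval is \emph{$B$-calm} for a pair $\{i,j\}$ if no third particle comes within $B\e$ of $i$ or $j$ during it, and
\begin{equation}\label{calm}
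\int\sum_{l\in\{i,j\}}\sum_{k\ne i,j}\Big(\frac\e{|x_k-x_l|}\Big)^{s+1}\frac{dt}\e\le B^{-s}.
\end{equation}
Consider a calm interval of length at most $\Delta$ on which the pair stays $R\e$ apart. Its velocities change by $O(B^{-s})$, and free extrapolation predicts its positions up to $O(\Delta B^{-s})$.

We say that the pair is \emph{$\Delta$-aimed} if $x_j-x_i$ is within $C_0K\e b_*$ of the segment $[0,2\Delta](v_i-v_j)$, for a large constant $C_0$. By \eqref{marg}, the mean number of such pairs is $O(NKb_*\Delta)$.

\begin{lemma}\label{pred}
The mean number of $c\in\K$ for which $[t_c-\Delta,t_c]$ is not $B$-calm is $O(NKb_*B\Delta)$, with a constant independent of $K$.
\end{lemma}
\begin{proof}
Follow the pair backwards from $t_c$ until calmness fails, at a time $t$. On $[t,t_c]$ the pair is $\Delta$-aimed and its two particles do not meet. So these intervals are disjoint for distinct encounters of the same pair.

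In the first case of failure, a third particle crosses a circle of radius $B\e$ at time $t$. The flux formula counts $O(NKb_*\Delta\cdot NB\e)$ such events. In the second case, equality holds in \eqref{calm}. Sum the integrand of \eqref{calm} over aimed pairs, keeping only distances larger than $B\e$. The mean of this sum is $O(NKb_*\Delta\cdot B^{1-s})$, and we divide by $B^{-s}$.
\end{proof}

For dyadic $D\in[1,\tau/\sqrt h]$, we say that $c\in\K$ is \emph{calm at scale $D$} if it is so for $\Delta=\tau/D$ and $B=b_*D^{-1/(s+1)}$. Every $c\in\K$ is calm at the largest scale. Let $D_c$ be the smallest scale at which it is calm. With constants now depending on $K$, Lemma \ref{pred} and \eqref{int} give
\begin{equation}\label{scale}
\E\,\#\{c:D_c=D\}\lesssim Nb_*D^{-1-\frac1{s+1}} .
\end{equation}

For a dyadic interval $I$ of length $\tau/D$, let $\nu_{i,I}$ be the number of $j$ such that $\{i,j\}$ is $|I|$-aimed at the left end of $I$. It bounds the number of encounters $c$ of $i$ with $t_c\in I$ which are calm at scale $D$. By \eqref{marg},
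\begin{equation}\label{fact}
\E\big[\nu_{i,I}(\nu_{i,I}-1)\cdots(\nu_{i,I}-p+1)\big]\le C_pD^{-p}.
\end{equation}
We may therefore include in $\Upsilon_\e$ that all $\nu_{i,I}\le R$.

Let $\mathcal B$ be a random set of couples $(i,I)$ with $|I|=\tau$ and $\E|\mathcal B|\le\vartheta Nb_*$, where $\vartheta\le1$ is fixed. Apply Lemma \ref{pred}, \eqref{fact} and the Cauchy--Schwarz inequality at a scale $D\asymp\vartheta^{-1/3}$. We obtain
\begin{equation}\label{UI}
\E\sum_{(i,I)\in\mathcal B}\#\{c\in\K:i\in c,\ t_c\in I\}\lesssim Nb_*\big(D^{-1}+\sqrt{\vartheta D}\big)\lesssim\vartheta^{1/3}Nb_* .
\end{equation}

\section{Estimation of the response}\label{sec:net}
Fix a trajectory in $\Upsilon_\e$. The \emph{kicked particle} of $c\in\K$ is the one with the smaller index, and $e_c$ is the direction of its velocity relative to the other one.

A \emph{displacement} $u$ assigns vectors $u^-,u^+\in\R^2$ to the beginning and the end of each good couple. We require that it vanish at both ends of each run. We also require that it be continuous inside the runs, except that the kicked particle of $c\in\K$ may have a jump $[u]_c$ at time $t_c$. Let $\U$ be the space of displacements without jumps.

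Let $Q(u)$ be the sum of the forms \eqref{Qloc} over the isolated encounters, and of $h^{-1}|u^+-u^-|^2$ over the other good couples. Extend $u$ by zero outside the runs. Since the maps $O$ are orthogonal, any $u\in\U$ which vanishes at a grid time $t'$ satisfies, at all grid times $t$,
\begin{equation}\label{poinc}
\sum_i|u_i(t)|^2\le|t-t'|\,Q(u).
\end{equation}
This applies with $t'=0$, so $Q$ is a scalar product on $\U$. By \eqref{pos}, every displacement satisfies
\begin{equation}\label{sig}
\sum_c|\kappa_c|\,\sigma_c(u)^2\le2Q(u).
\end{equation}

\subsection{Variation of the determinant}
Set
\[
\mathcal D=\log\det Q|_\U+\sum_c\log|1+g_c\kappa_c|,\qquad G_c=\sup_{u\in\U\setminus\{0\}}\frac{\ell_c(u)^2}{Q(u)}\le\frac1{\lambda_c}.
\]
For a weak encounter,
\[
\pi_c:=\frac{\partial\mathcal D}{\partial\log\kappa_c}=\frac{g_c\kappa_c+\lambda_cG_c}{1+g_c\kappa_c}\in[0,1].
\]
In view of Lemma \ref{disp}(iii), the first variation of $-\mathcal D$ is given by the linear form $S$ below:
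\[
S(u)=(s+1)\sum_{c\text{ weak}}\frac{\pi_c\sigma_c(u)}{b_c},\qquad\mathsf S^2=\sum_{c\text{ weak}}\frac{\pi_c^2}{\kappa_cb_c^2}.
\]
By \eqref{sig}, the sum of the absolute values of the terms of $S(u)$ is $O(\mathsf S\,Q(u)^{1/2})$.

\begin{prop}\label{score}
We have $\E\,\mathsf S^2\lesssim Nb_*^{-2}$.
\end{prop}
\begin{proof}
We first prove a deterministic bound, for dyadic $\gamma\ge\tau$:
\begin{equation}\label{weak}
\sum_{c:\,G_c>\gamma}\lambda_cG_c\lesssim N/\gamma .
\end{equation}
Let $\U'\subset\U$ consist of the displacements which vanish at all multiples of $\gamma/8$. Its codimension is $O(N/\gamma)$. By \eqref{poinc}, the analogue $G_c'$ of $G_c$ for $\U'$ is at most $\gamma/4$. Let $(u_n)$ be an orthonormal basis of the orthogonal complement of $\U'$. Then
\[
\sum_c\lambda_c(G_c-G_c')=\sum_n\sum_c\lambda_c\ell_c(u_n)^2\le\operatorname{codim}\U' ,
\]
which proves \eqref{weak}.

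If $|b_c|\le b_*\max(1,w_c)$ we use $\pi_c\le1$. By \eqref{kappa} and \eqref{int}, these encounters contribute $O(Nb_*^{-2})$ on average.

We sort the others into dyadic classes $|b_c|\asymp Db_*$, and use $\pi_c^2/\kappa_c\lesssim\lambda_c(h^2+G_c^2)$. In one class $G_c\le1/\lambda_c\lesssim\tau D^{s+2}$. By \eqref{weak}, each dyadic range of $G_c$ above $\tau$ contributes $O(N)$ to $\sum\lambda_cG_c^2$. There are $O(\log2D)$ such ranges. The remaining terms are bounded by $C\tau^2\sum\kappa_c$, whose mean is $O(ND^{-s})$. The total is $O\big(Nb_*^{-2}\sum_DD^{-2}\log2D\big)$.
\end{proof}

\subsection{Energy of the kicks}
For $c\in\K$, put $\Delta_c=\tau/D_c$ if the kicked particle is good on $[t_c-\tau/D_c,t_c]$, and $\Delta_c=\sqrt h$ otherwise. Let $\su^c$ move the kicked particle by $-e_c^\perp(1-(t_c-t)/\Delta_c)$ on $[t_c-\Delta_c,t_c]$, and vanish after $t_c$ and everywhere else. Its only jump is $[\su^c]_c=e_c^\perp$.

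For weights $W=(W_c)_{c\in\K}$ set
\[
\mathsf Q(W)=\sup_{|W'_c|\le|W_c|}Q\Big(\sum_cW_c'\su^c\Big).
\]
Averaging over random signs gives $\sum_cW_c^2Q(\su^c)\le\mathsf Q(W)$.

\begin{prop}\label{energy}
There is a bounded function $\varpi$, depending on $K$, with $\varpi(\vartheta)\to0$ as $\vartheta\to0$, such that the following holds. If random weights satisfy $|W_c|\le1$ and $\E\sum_c|W_c|\le\vartheta Nb_*$, then
\[
\E\,\mathsf Q(W)\le(\varpi(\vartheta)+o(1))\,Nb_*^2 .
\]
In particular $\E\,\mathsf Q(1)\lesssim Nb_*^2$.
\end{prop}
\begin{proof}
Since $\nu_{i,I}\le R$, each bad couple forces $\Delta_c=\sqrt h$ for $\prec1$ encounters. The corresponding $\su^c$ are carried by disjoint flights and have energy $h^{-1/2}$ each. Their contribution is $\prec N\sqrt h$.

For the others, let $D=D_c$ and $B=b_*D^{-1/(s+1)}$. The encounters $c'$ of the kicked particle in the calm interval have $|b_{c'}|\gtrsim B$, so they are weak. Each contributes $\gtrsim w_{c'}^{-1}|b_{c'}|^{-s}$ to \eqref{calm}. Hence $\sum\lambda_{c'}\lesssim\e^{-1}B^{-s-1}\asymp Db_*$, and $Q(\su^c)\lesssim Db_*$.

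Let $n_{i,I}\le\nu_{i,I}$ be the sum of $|W_c|$ over the encounters with $D_c=D$, kicked particle $i$ and $t_c\in I$, where $|I|=\tau/D$. Each local term of $Q$ meets at most four of these groups. So the scale $D$ has energy $O(Db_*\sum n_{i,I}^2)$. For any $n\ge2$ we have
\[
n_{i,I}^2\le n\,n_{i,I}+Cn^{-1}\nu_{i,I}(\nu_{i,I}-1)(\nu_{i,I}-2).
\]
By \eqref{scale}, \eqref{fact} and the triangle inequality,
\[
\Big(\frac{\E\,\mathsf Q(W)}{Nb_*^2}\Big)^{1/2}\lesssim\sum_D\Big(n\min\big(\vartheta D,D^{-\frac1{s+1}}\big)+\frac1{nD}\Big)^{1/2}+o(1).
\]
The series is bounded in $\vartheta$. It tends to $0$ when $\vartheta\to0$ and then $n\to\infty$.
\end{proof}

We add to $\Upsilon_\e$ the conditions $\mathsf S^2\prec N$ and $\mathsf Q(1)\prec N$.

\section{Kicked pseudotrajectories}\label{sec:kick}
\subsection{Definition of pseudotrajectories}
The \emph{pattern} of a trajectory in $\Upsilon_\e$ is the list of its bad couples, its excluded couples, and the particles and time intervals of its bad pieces. There are at most $\exp(R^CN\sqrt h)$ patterns.

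Let $Z$ list the initial states of the bad pieces and of the good couples. Let $F(Z)$ list their final states, as in Lemma \ref{stab}. The map $F$ depends only on the pattern. It is a composition of Hamiltonian flows and exchanges of coordinates, so it is injective and preserves volume.

At each junction, the \emph{mismatch} is the prescribed state minus the incoming state. Let $\Theta(Z)$ list the mismatches inside the runs, and let $\xi(Z)\in\R^m$ list the others. Then $m\prec Nh$. True trajectories solve $\Theta=0$ and $\xi=0$. We release the second equation, and describe the resulting pseudotrajectories by three lists of $4N+m$ numbers:
\begin{itemize}
\item $\zeta^-$, the initial states of the runs and of the bad pieces;
\item $\zeta^+$, their final states;
\item $y$, the initial states of the bad pieces and the positions at both ends of the runs.
\end{itemize}

By Lemmas \ref{stab} and \ref{disp}, the end positions of the good couples and the initial states of the bad pieces are coordinates for $Z$. They range over a convex \emph{box}, in which the former move by at most $20\eta\e$ and the latter by at most $\e^C$. Distinct pieces stay $R\e/2$ apart on the box, by Lemma \ref{disp}(iv) and because no third particle is near a clean encounter.

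Keep $y$ at its true value and move the positions by $\e u$, for a displacement $u$. The norm $\|u\|^2=Q(u)+\sum_c|[u]_c|^2$ dominates $h^C$ times the Euclidean norm. By Lemma \ref{disp}(i), the velocities match inside the runs exactly when
\begin{equation}\label{EL}
Q(u,\cdot)=\mathcal N(u)\quad\text{as linear forms on }\U,
\end{equation}
where $\mathcal N(0)=0$ and $\mathcal N$ is $O(\eta)$-Lipschitz from $\|\cdot\|$ to the dual norm of $Q$. It follows that $\Theta=0$ has exactly one solution in the box for each $y$ within $\e^C$ of the true value.

We cut $y$-space into cubes of side $\e^{C_1}$, with $C_1$ a large absolute constant. The \emph{cell} of the trajectory is the set of these solutions when $y$ ranges over its cube. Two cells with the same pattern are equal or disjoint. On a cell $d\zeta^-=d\zeta^+=\rho\,dy$ for some density $\rho$. The next statement is proved in Section \ref{sec:path}.

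\begin{prop}\label{cost}
Fix a pattern and a cell over a cube $\mathsf C$. The initial data of $\Upsilon_\e$ with this pattern and this cell have Lebesgue measure at most $\exp(R^CN\sqrt h)\,|\mathsf C|\sup\rho$.
\end{prop}

\subsection{The main inequality}
On the box, the encounters of $\K$ with $|b_c|\le Kb_*/2$ can be recognized from the pattern and the states at the beginning of their step. To do so, extrapolate the non-excluded particles freely over the step. List their closest approaches at distance at most $Kb_*\e$ in chronological order, and discard those which involve a particle already used. A predicted approach can fail to occur only after an earlier encounter with $|b|\le b_*$, since the other encounters move a particle by $O(\e b_*^2)\ll R\e$ in one step. Such an approach is therefore discarded. The procedure works equally well if the positions are changed by $O(a\e)$.

\begin{definition}
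A \emph{rule} is a formula, the same for all trajectories, which attaches a number $W_c\in[-\frac12,\frac12]$ to each encounter recognized in this way. It may involve the states of the two particles of $c$ at grid times, and the impact parameters and velocities of their recognized encounters. At time $t_c$ it involves only $b_c$ and velocities. We put $W_c=0$ on the rest of $\K$.

We require that $W_c$ be $C^2$ in $(b_{c'})_{c'\in\K}$ and in the other variables, with derivatives $O(h^{-C})$. Write $\partial_{c'}=\partial/\partial b_{c'}$. The matrix $\partial W=(\partial_{c'}W_c)$ must be bounded in operator norm, and Lipschitz in $b$ from $\ell^2$ to the Hilbert--Schmidt norm, uniformly in $\e$.

The rule is \emph{forward} if $W_c$ involves only times $\le t_c$, and \emph{backward} if it involves only times $\ge t_c$.
\end{definition}

\begin{prop}\label{key}
Let $W^-$ be a forward rule, $W^+$ a backward rule, and $W=W^--W^+$. For every $\delta>0$, with probability tending to $1$, the true trajectory satisfies
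\[
\Big|\sum_c\partial_cW_c^-\Big|\le C\,\mathsf S\,\mathsf Q(W)^{1/2}+2\sum_c\Big(\sum_{c'}\frac{|\partial_{c'}W_c|^2}{|\kappa_{c'}|}\Big)^{1/2}Q(\su^c)^{1/2}+\delta N .
\]
\end{prop}

In the next three subsections $W$ denotes a single rule, forward or backward. We return to the pair $W^\pm$ at the end.

\subsection{Shadowing}
Only the energy of the response is controlled, and not its supremum. We make up for this by giving up the equations at a few junctions, called \emph{pins}. An identity between linear forms holds \emph{off the pins} if it holds on the elements of $\U$ which vanish at the pins.

\begin{lemma}\label{pin}
Let $\mathsf f$ be a linear form on $\U$ with dual norm $\|\mathsf f\|$, and let $r>0$. There is $u\in\U$ with $Q(u)\le\|\mathsf f\|^2$ and $|u|_\infty\le r$, such that $Q(u,\cdot)=\mathsf f$ off at most $T\|\mathsf f\|^2/r^2$ pins.
\end{lemma}
\begin{proof}
Start with no pins, and let $u$ represent $\mathsf f$ on the subspace defined by the current pins. If $|u|>r$ at a junction, add it to the pins. The new representative is an orthogonal projection of the old one. By \eqref{poinc}, its energy is smaller by at least $r^2/T$.
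\end{proof}

A \emph{first approximation} for $W$ is a displacement $u^1$ such that, with $W_c$ evaluated on the true trajectory,
\[
[u^1]_c=aW_ce_c^\perp,\quad|u^1|_\infty\le4\eta,\quad Q(u^1)\prec a^2N,\quad Q(u^1,\cdot)=0\text{ off }\prec N\sqrt h\text{ pins}.
\]
To construct one, let $\su=a\sum W_c\su^c$. Then $|\su|_\infty\prec a$, because $\nu_{i,I}\le R$. Add to $\su$ the output of Lemma \ref{pin} for $\mathsf f=-Q(\su,\cdot)$ and $r=\eta$. Since $a^2/\eta^2=\sqrt h$, we obtain a first approximation which also satisfies
\begin{equation}\label{first}
|u^1|_\infty\le2\eta,\qquad Q(u^1)\le4a^2\mathsf Q(W).
\end{equation}

Starting from any first approximation, we now solve \eqref{EL} off pins, together with the kick condition
\begin{equation}\label{kick}
[u]_c=aW_c(u)\,e_c^\perp(u),\qquad c\in\K .
\end{equation}
The right side is evaluated on the displaced states, after the kicks. By \eqref{sig} and Lemma \ref{disp}, it is $O(a)$-Lipschitz from $\|\cdot\|$ to $\ell^2$.

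Put $u^0=0$. We define $u^{p+1}-u^p$ by solving the linear problem whose data are the increments of the right sides of \eqref{EL} and \eqref{kick} between $u^{p-1}$ and $u^p$. The jumps are produced by linear ramps of duration $\sqrt h$, at the cost of a factor $h^{-1/4}$ in norm. The rest is given by Lemma \ref{pin} with $r=2^{-p}\eta$. Since $ah^{-1/4}=\eta$,
\[
\|u^{p+1}-u^p\|\le C\eta\,\|u^p-u^{p-1}\| .
\]
The ramps add up to $O(a)$ in supremum norm, so the iterates stay in the box. They converge to a solution $u$, with $\prec N\sqrt h$ pins in total, such that
\begin{equation}\label{sol}
|u|_\infty\le6\eta,\qquad\|u-u^1\|\prec a\eta\sqrt N .
\end{equation}

At the pins the velocities have mismatches. We round them to multiples of $\e^{C_1}$ and regard them as prescribed constants. By the contraction principle, the equations with these constants have a solution within $\e$ of $u$ for each $y$ in the cube. These solutions form the \emph{kicked cell}. Its \emph{label} consists of the pattern, the pins and the rounded mismatches. There are at most $\exp(R^CN\sqrt h)$ labels.

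Write $\zeta=\zeta^-$ for a forward rule and $\zeta=\zeta^+$ for a backward rule.

\begin{lemma}\label{inj}
Consider distinct cells, each with one kicked cell, all with the same label. The kicked cells are disjoint, and $\zeta$ is injective on their union.
\end{lemma}
\begin{proof}
Suppose that two kicked cells share a point. They lie over the same cube. The two parametrizations of $Z$ are local inverses of the same map and agree at this point. Hence they agree on the intersection of the two boxes, which is convex. By \eqref{sol}, both cells lie in this intersection. They coincide by uniqueness of the solution of $\Theta=0$.

For a forward rule, $\zeta^-$ and the label determine the pseudotrajectory step by step. Indeed, we recognize the encounters of a step before the kicks, and $b_c\mapsto b_c-aW_c$ is injective. For a backward rule we start from $\zeta^+$ and invert the flow on the last step. We then subtract the kicks and the prescribed mismatches, and continue backwards.
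\end{proof}

\subsection{The Jacobian}
For $j\in\R^\K$, let $u^j$ minimize $Q$ among the displacements with jumps $j_ce_c^\perp$. Define the matrix $\Gamma$ by $(\Gamma j)_c=\sigma_c(u^j)$ for $c\in\K$. Define $\Gamma_u$ in the same way from $Q_u$ and $\sigma_u$. By \eqref{sig},
\begin{equation}\label{Gam}
\sum_{c'}|\kappa_{c'}|\,\Gamma_{c'c}^2\le2Q(\su^c).
\end{equation}
Using also the ramps of duration $\sqrt h$ and $Q_u=(1+O(\eta))Q$, we get
\begin{equation}\label{Gam2}
\|\Gamma_u\|_{\rm op}\lesssim h^{-1/4},\qquad\|\Gamma\|_{\rm HS}\prec\sqrt N,\qquad\|\Gamma_u-\Gamma\|_{\rm HS}\prec\eta\sqrt N .
\end{equation}
Let $\iota=1$ for a forward rule and $\iota=0$ for a backward rule. On the true trajectory put
\[
\mathcal X=a^{-1}S(u^1)+\Tr(\partial W\,\Gamma)-\iota\Tr\partial W .
\]

\begin{lemma}\label{jac}
On the kicked cell $d\zeta=\rho'\,dy$, and $|\log\rho'-\log\sup\rho-a\mathcal X|\prec a\eta N$.
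\end{lemma}
\begin{proof}
Let $\Theta'$ be $\Theta$ minus the kicks and the prescribed mismatches. For almost every $y$, using the analytic expression of $F$ which is in force,
\[
\rho'=\Big|\det\frac{\partial(\zeta,\Theta')}{\partial Z}\Big|\Big/\Big|\det\frac{\partial(y,\Theta')}{\partial Z}\Big| .
\]
For a forward rule the first matrix is block triangular in time, with determinant $\prod_c(1-a\partial_cW_c)$. For a backward rule we use $F(Z)$ as variables. The matrix is then triangular in reversed time, and its determinant has modulus $1$.

In the second determinant we pass to the coordinates of the box. By Lemma \ref{disp}(ii), this produces the factor $\prod_c|1+g_c\kappa_c(u)|$. Without kicks, the remaining linear map is $u'\mapsto([u'],Q_u(u',\cdot)|_\U)$, with determinant $\det Q_u|_\U$. The kicks multiply this by $\det(1-a\,\partial W\,\Gamma_u)$. The errors in Lemma \ref{disp} are $O(\e^{1/4})$ in operator norm, the inverse matrix is $O(h^{-C})$, and the dimension is $O(N/h)$. The dependence of the kicks on the variables other than $b$ is absorbed in these errors. Hence
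\[
\log\rho'=\text{const}-\mathcal D(u)-\log\det(1-a\,\partial W\,\Gamma_u)+\iota\sum_c\log(1-a\partial_cW_c)+O(N\e^{1/5}),
\]
where $\mathcal D(u)$ is computed with the $\kappa_c(u)$, and $\partial W$ is taken at $u$. In the same way $\log\rho=\text{const}-\mathcal D+O(N\e^{1/5})$ on the whole cell.

We expand each term. On the box, each $\pi_c$ changes by a factor $1+O(\eta)$. So Lemma \ref{disp} gives
\[
\mathcal D-\mathcal D(u)=S(u)+O\big(\eta\,\mathsf S\,\|u\|+N\e^{1/5}\big).
\]
By \eqref{sol}, this is $S(u^1)$ up to an error $\prec a\eta N$. The matrix $\partial W$ has Hilbert--Schmidt norm $\prec\sqrt N$, and it changes by $\prec a\sqrt N$ in that norm between $0$ and $u$. By \eqref{Gam2}, the other two terms therefore equal $a\Tr(\partial W\,\Gamma)$ and $-a\iota\Tr\partial W$, up to errors $\prec a\eta N$.
\end{proof}

\subsection{Comparison of volumes}
\begin{proof}[Proof of Proposition \ref{key}]
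Fix a single rule and $\delta>0$. Let $\mathcal A\subset\Upsilon_\e$ be the set of data for which some first approximation has $\mathcal X\ge\delta N$. For each pattern and each cell arising from $\mathcal A$, choose one such trajectory and construct its kicked cell.

Equip $\zeta$-space with the measure $\mathcal Z^{-1}e^{-\mathcal H}d\zeta$. Here $\mathcal H$ is evaluated on the $N$ states at time $0$ for a forward rule, and at time $T$ for a backward rule. The region where all speeds are at most $2\V$ has mass at most $(C\V)^m$.

The chosen true trajectory has the same energy at times $0$ and $T$. On its cell and on its kicked cell, $\mathcal H$ differs from this value by $O(N\e^{1/2})$. By Lemma \ref{jac} and Proposition \ref{cost}, the probability of the cell is at most
\[
\exp\big(R^CN\sqrt h-\tfrac12\delta aN\big)\times(\text{mass of the kicked cell}).
\]
By Lemma \ref{inj}, these masses add up to at most $(C\V)^m$ for each label. Summing over labels, and recalling that $a=h^{1/3}$,
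\[
\mathbb P_\e(\mathcal A)\le\exp\big(R^CN\sqrt h-\tfrac12\delta aN\big)\longrightarrow0 .
\]
The same holds for $-W$. So with probability tending to $1$, we have $|\mathcal X|\le\delta N$ for all first approximations.

Now let $W=W^--W^+$. Take first approximations $u_+^1$ for $W^+$ and $u^1$ for $W$, both satisfying \eqref{first}. Their sum is a first approximation for $W^-$. Subtracting the two values of $\mathcal X$ gives
\[
\big|a^{-1}S(u^1)+\Tr(\partial W\,\Gamma)-\Tr\partial W^-\big|\le2\delta N .
\]
We bound the first term by \eqref{first} and the second by \eqref{Gam}.
\end{proof}

\section{Estimation of the pathological part}\label{sec:path}
We prove Proposition \ref{cost}. Inside a cell, the true trajectories are the zeros of $\xi$. We need a lower bound on a Jacobian of $\xi$, and an upper bound on the number of zeros.

\begin{lemma}\label{minor}
At each trajectory of $\Upsilon_\e$, there is a set $I$ of $m$ coordinates of $y$ such that $|\det\partial\xi/\partial y_I|\ge\exp(-R^CN\sqrt h)$.
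\end{lemma}
\begin{proof}
Let $\mathsf M$ be the differential of $F$, where each final state is relabelled as the initial state of the next piece. It is strictly triangular in time. Keep the data at time $0$ fixed and $\Theta=0$. Then $\delta Z=(1-\mathsf M)^{-1}\delta\xi$. The resulting matrix $\partial y/\partial\xi$ is a right inverse of $\partial\xi/\partial y$. By the Cauchy--Binet formula, it suffices to show that
\begin{equation}\label{wedge}
\log\big\|\textstyle\bigwedge^m(1-\mathsf M)^{-1}\big\|\prec N\sqrt h .
\end{equation}

Cut $[0,T]$ into windows $J$ of length $\sqrt h$. Let $\mathsf M_J$ consist of the rows of $\mathsf M$ which are outputs of pieces lying in $J$. Then $1-\mathsf M=\prod_J(1-\mathsf M_J)$, in chronological order. Let $\mathsf M_J'$ be obtained from $\mathsf M_J$ by deleting the $n_J$ rows which come from excluded couples. Then $\sum_Jn_J\prec N\sqrt h$.

If we remove the forces between pieces, every chain of entries of $\mathsf M_J'$ contains at most one encounter and otherwise only free flights. These forces are negligible, so $(1-\mathsf M_J')^{-1}=O(\e^{-C})$.

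The matrix $(1-\mathsf M_J')^{-1}(1-\mathsf M_J)$ has determinant $1$ and norm $O(\e^{-C})$. It is the identity on a subspace of codimension $n_J$, so at most $n_J$ of its singular values exceed $1$. The product of those below $1$ is therefore at least $\e^{Cn_J}$. Thus
\[
\big\|\textstyle\bigwedge^m(1-\mathsf M_J)^{-1}\big\|\le\e^{-C(m+n_J)}.
\]
There are $T/\sqrt h$ windows and $m\prec Nh$. This gives \eqref{wedge}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cost}]
Let $Z_0$ be the data at time $0$. The change of variables $\zeta^-\mapsto(Z_0,\xi)$ is unipotent. On the part of $\{\xi=0\}$ where the minor $I$ does not vanish, we thus have
\[
dZ_0=\rho\,|\det\partial\xi/\partial y_I|^{-1}dy_{I^c} .
\]
There are at most $\e^{-Cm}$ sets $I$, and $y_{I^c}$ ranges over a set of volume $\e^{-C_1m}|\mathsf C|$. By Lemma \ref{minor}, it remains to fix $I$ and $y_{I^c}$ and to show that at most $\e^{-Cm}$ zeros $y_I$ have $|\det\partial\xi/\partial y_I|\ge e^{-N}$.

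The differential of $Z\mapsto(y,\Theta)$ has inverse $O(\e^{-C})$. By Lemma \ref{stab}(iii), $\xi$ is therefore a holomorphic function of $y$, bounded by $1$, on a polydisk of radius $\e^C$ which is much larger than the cube. Its Taylor polynomial of degree $N^3$ approximates it in $C^1$ within $2^{-N^3}$ on the doubled cube.

At each of the zeros in question, the inverse of $\partial\xi/\partial y_I$ has norm at most $e^{2N}$. These zeros are thus $e^{-3N}$-separated. Each lies within $e^{-N^2}$ of a non-degenerate zero of the polynomial system. By B\'ezout's theorem there are at most $N^{3m}$ of them.
\end{proof}

\section{Treatment of the limit}\label{sec:lim}
\subsection{Molecular chaos}
Let $f$ be smooth with compact support in $\{v\ne v_*\}$, with $0\le f\le1/4$. Let $\varrho\ge0$ be smooth with compact support in $\R$ and integral $1$. Put
\[
\bar f(v)=\int f(v,v_*)\,|v-v_*|\,M(v_*)\,dv_*,\qquad\varrho_k(b)=\frac1{kb_*}\varrho\Big(\frac b{kb_*}\Big).
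\]
For a particle $i$ and a time interval $J$, define
\[
X_{i,J}(\varrho)=\sum_{c=\{i,j\}\in\K,\ t_c\in J}\varrho(b_c)\,f(v_i,v_j).
\]
We always take $K$ so large that the functions of $b$ are supported in $|b|<Kb_*/2$. Then $X_{i,J}$ does not depend on $K$.

\begin{prop}\label{chaos}
Let $J_0=[t,t')\subset[1,T-1)$ have dyadic endpoints. Let $\mathsf g_i=\mathsf g(z_i(t_1),\dots,z_i(t_n))$, where $\mathsf g$ is smooth with compact support, $|\mathsf g|\le1$, and the times $t_l\in[0,t)$ are dyadic. Then
\[
\frac1N\sum_i\mathsf g_i\Big(X_{i,J_0}(\varrho)-\int_{J_0}\bar f(v_i)\,dt\Big)\longrightarrow0\quad\text{in probability.}
\]
\end{prop}
\begin{proof}
For a small $k>0$, we replace $\varrho$ first by $\varrho_k$ and then by $\varrho_{1/k}$.

\smallskip\noindent\emph{Step 1: below the scale $b_*$.} Let $\varphi$ be the compactly supported primitive of $\varrho-\varrho_k$. Take $K=2$, $W^+=0$, and
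\[
W_c^-=\mathbf 1_{t_c\in J_0}\,\varphi(b_c)\big(\mathsf g_if(v_i,v_j)+\mathsf g_jf(v_j,v_i)\big).
\]
This is a forward rule, and $\sum_c\partial_cW_c^-=\sum_i\mathsf g_iX_{i,J_0}(\varrho-\varrho_k)$.

By \eqref{int}, $\E\sum|W_c|\lesssim kNb_*$. By Propositions \ref{score} and \ref{energy}, the first term in Proposition \ref{key} has mean $O(N\varpi(Ck)^{1/2})+o(N)$. On the support of $f$ we have $|\kappa|\gtrsim\e^{-1}(1+|b|)^{-s-1}$. So the second term has mean at most
\[
C\Big(N\e\int\varphi'(b)^2(1+|b|)^{s+1}db\Big)^{1/2}\big(\E\,\mathsf Q(1)\big)^{1/2}\lesssim Nk^{s/2}+o(N).
\]
Hence $N^{-1}\sum_i\mathsf g_iX_{i,J_0}(\varrho-\varrho_k)$ tends to $0$ in probability when $\e\to0$ and then $k\to0$.

\smallskip\noindent\emph{Step 2: across the scale $b_*$.} Fix $k$, on which constants may now depend. Let $\varphi$ be the compactly supported primitive of $\varrho_k-\varrho_{1/k}$. We show that
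\begin{equation}\label{hopf}
\frac1N\sum_i|X_{i,J_0}(\varphi')|\longrightarrow0\quad\text{in probability.}
\end{equation}

Put $A_{i,J}=X_{i,J}(\varphi')/|J|$, $\Psi=\log\cosh$ and $\psi=\tanh$. For dyadic $L$ let
\[
\Phi(L)=\E\,\frac\tau N\sum_i\sum_{t\in\tau\mathbb Z}\Psi\big(A_{i,[t,t+L\tau)}\big).
\]
By \eqref{int}, $0\le\Phi(L)\le C$. Since $\Psi$ is convex and $\psi$ is $1$-Lipschitz,
\[
\tfrac12\big(\Psi(x)+\Psi(x')\big)-\Psi\big(\tfrac{x+x'}2\big)\ge\tfrac18|\psi(x)-\psi(x')|^2 .
\]
In particular $\Phi$ is non-increasing. Given a large integer $p$, some $L\in[2^p,2^{2p}]$ has $\Phi(L)-\Phi(2L)\le C/p$. Choosing the best of the $L$ offsets, we find a partition of time into intervals $J$ of length $L\tau$ such that
\begin{equation}\label{meta}
\E\,\frac{L\tau}N\sum_{i,J}|\psi(A_{i,J})-\psi(A_{i,J^+})|^2\le\frac Cp .
\end{equation}
Here $J^-$ and $J^+$ are the intervals before and after $J$. Passing to a subsequence, we may assume that $L$ does not depend on $\e$.

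We next introduce a cutoff on the number of encounters. Let $\chi_0(c)\in[0,1]$ be a smooth compactly supported function of $(b_c/b_*,w_c)\in\R\times(0,\infty)$, equal to $1$ on the support of $\varphi f$. For $i\in c$ and $t_c\in J$, let $n_{i,c}^-$ be the sum of $\chi_0(c')^2$ over the earlier encounters $c'\in\K$ of $i$ in $J^-\cup J$. Let $n_{i,c}^+$ be the same sum over its later encounters in $J\cup J^+$. Let $\chi:\R_+\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. With $j$ the partner of $i$ in $c$, define
\[
W_c^\pm=\varphi(b_c)\sum_{i\in c}f(v_i,v_j)\,\psi(A_{i,J^\pm})\,\chi\big(L^{-3/2}n_{i,c}^\pm\big).
\]
For each $(i,J)$, at most $2L^{3/2}+1$ terms are non-zero. Each term has a gradient and a Hessian in $b$ of bounded norm, because $|\nabla_bn^\pm|^2\lesssim n^\pm/b_*^2$. So $W^-$ is a forward rule and $W^+$ is a backward rule.

Put $\epsilon_c=1$ if a particle of $c$ has more than $L^{3/2}$ encounters of $\K$ in $J^-\cup J\cup J^+$. Otherwise put
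\[
\epsilon_c=\tfrac12\max_{i\in c,\ \pm}|\psi(A_{i,J^\pm})-\psi(A_{i,J})| .
\]
By \eqref{int}, the first case concerns a mean fraction $O(L^{-1/2})$ of the couples $(i,J)$. By \eqref{meta}, the differences exceed $p^{-1/3}$ for a mean fraction $O(p^{-1/3})$ of them. So \eqref{UI} gives $\E\sum_c\epsilon_c\le\vartheta_pNb_*$, with $\vartheta_p\to0$ as $p\to\infty$.

For $W=W^--W^+$ we have
\[
|W_c|\lesssim\epsilon_c,\qquad|\partial_cW_c|\lesssim\frac{\epsilon_c}{b_*},\qquad\sum_{c'\ne c}|\partial_{c'}W_c|^2\lesssim\frac{L^{3/2}}{(Lb_*)^2}.
\]
All encounters involved have $|\kappa|\gtrsim b_*$. The first two terms in Proposition \ref{key} are thus at most
\[
C\,\mathsf S\,\mathsf Q(\epsilon)^{1/2}+Cb_*^{-3/2}|\K|^{1/2}\big(\mathsf Q(\epsilon)^{1/2}+L^{-1/4}\mathsf Q(1)^{1/2}\big).
\]
The mean of this quantity is $O\big(N(\varpi(\vartheta_p)^{1/2}+L^{-1/4})\big)+o(N)$. On the other hand,
\[
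\sum_c\partial_cW_c^-=L\tau\sum_{i,J}A_{i,J}\,\psi(A_{i,J})+O\Big(\frac1{b_*}\sum_c\epsilon_c\Big).
\]
So $N^{-1}L\tau\sum A_{i,J}\psi(A_{i,J})$ tends to $0$ in probability when $\e\to0$ and then $p\to\infty$. Since $x\psi(x)\gtrsim\min(x^2,|x|)$, the same holds for $N^{-1}L\tau\sum|A_{i,J}|$. This bounds the left side of \eqref{hopf}, up to boundary terms of mean $O(L\tau)$.

\smallskip\noindent\emph{Step 3: above the scale $b_*$.} Here $K\asymp1/k$, and constants do not depend on $k$. Let $I\subset J_0$ be a dyadic interval of length $\tau$, with left end $t_I$. Let $Y_{i,I}$ be the sum of $\varrho_{1/k}(b)f(v_i,v_j)$ over the $j$ whose free extrapolation from $t_I$ has its closest approach to that of $i$ during $I$, with the extrapolated parameters. Computing two moments with \eqref{marg} gives
\[
\E|Y_{i,I}-\tau\bar f(v_i(t_I))|\le C\tau\sqrt k+o(\tau).
\]

We apply Lemma \ref{pred} with $\Delta=\tau$ and $B=b_*k^{1/(s+1)}$. On average, all but $O(NKb_*k^{1/(s+1)})$ encounters of $\K$ are calm. A calm encounter with velocities in the support of $f$ is predicted from $t_I$. The errors are $O(Kb_*k^{1/(s+1)})$ on the impact parameter, $o(1)$ on the velocities and $o(h^2)$ on the time.

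Conversely, follow a pair counted in $Y_{i,I}$ forwards, until it reaches distance $R\e$ or calmness fails. The pair stays aimed, so the proof of Lemma \ref{pred} gives the same bound on the number of failures. We may ignore the pairs with an encounter in progress at time $t_I$, and those whose encounter is not well isolated, since there are $o(N)$ of them.

The weight $\varrho_{1/k}$ is $O((Kb_*)^{-1})$ and its derivative is $O((Kb_*)^{-2})$. Therefore
\[
\E\sum_{i,I}|X_{i,I}(\varrho_{1/k})-Y_{i,I}|\le CNk^{\frac1{s+1}}+o(N).
\]
By \eqref{var}, the Riemann sum $\sum_I\tau\bar f(v_i(t_I))$ approximates $\int_{J_0}\bar f(v_i)\,dt$. We combine the three steps and let $k\to0$.
\end{proof}

\subsection{Linear Boltzmann equation}
\begin{proof}[Proof of Theorem \ref{main}]
Let $\phi\in C_c^\infty(\R^2)$. All but $o(N)$ particles are never excluded. For such a particle, $\phi(v_i(t'))-\phi(v_i(t))$ is the sum of the jumps $\phi(v')-\phi(v)$ over its encounters, up to a negligible error.

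For $|b|\ge2$ we have $|\theta|\lesssim\min(1,\alpha|b|^{-s})$, by the proof of Lemma \ref{scat}. So the jump is integrable for the measure in \eqref{int}. We approximate it in $L^1$ by linear combinations of products $f\varrho$. The errors are controlled by \eqref{int} and by stationarity. Proposition \ref{chaos} then gives
\begin{equation}\label{mart}
\frac1N\sum_i\mathsf g_i\Big(\phi(v_i(t'))-\phi(v_i(t))-\int_t^{t'}\mathcal L\phi(v_i)\,dt\Big)\longrightarrow0
\end{equation}
in probability. The convergence also holds in $L^1$, since $\mathcal L\phi\in L^1(M\,dv)$. By stationarity, and since $T$ is arbitrary, it holds for all dyadic times $0\le t_l<t<t'$.

Let $\Omega_\e$ be events invariant under permutations of the particles, with probability bounded below. Condition on $\Omega_\e$. By \eqref{var}, the finite-dimensional laws of $z_1$ converge along a subsequence. The limit has a version with $v$ right-continuous and of finite variation, and $\dot x=v$. Its initial law is $M\,dx\,dv$, by the static law of large numbers which follows from \eqref{marg}. Its one-time velocity marginals are bounded by $CM$. By \eqref{mart} and exchangeability, $v$ solves the martingale problem for $\mathcal L$ in the filtration of $(x,v)$.

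This problem has a unique solution. Indeed, in the variable $q=|v-v_*|b$, the jumps are driven by the measure $M(v_*)\,dv_*\,dq$, which does not depend on $v$. Up to its exit from a ball $|v|\le n$, a solution of the martingale problem is a weak solution of the stochastic equation driven by a Poisson measure with this intensity \cite{Ku}. Choose $C_n$ large. The jumps with $|q|\le C_n(1+|v_*|)$ have finite rate. For the others there is no contact, and $\theta$ is an analytic function of the small quantity $\mu=4\beta|v-v_*|^{s-2}|q|^{-s}$. These jumps are Lipschitz in $v$, with the integrable constant $C(1+|v_*|)^s|q|^{-s}$. Gronwall's lemma in $L^1$, applied between the jumps of the first kind, gives pathwise uniqueness. Uniqueness in law follows.

Hence the conditional law of $z_1$ converges to that of $\mathsf z$, whatever the events $\Omega_\e$. Now take for $\Omega_\e$ the event that the empirical mean in Theorem \ref{main} exceeds the claimed limit by $\delta$, or falls short of it by $\delta$. If its probability were bounded below along a subsequence, exchangeability would contradict this convergence. The theorem follows.
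\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} R. Alexander, Time evolution for infinitely many hard spheres, \emph{Comm. Math. Phys.} 49 (1976).
\bibitem{Ay} N. Ayi, From Newton's law to the linear Boltzmann equation without cut-off, \emph{Comm. Math. Phys.} 350 (2017).
\bibitem{BLLS} H. van Beijeren, O. E. Lanford, J. L. Lebowitz, H. Spohn, Equilibrium time correlation functions in the low-density limit, \emph{J. Stat. Phys.} 22 (1980).
\bibitem{BGS} T. Bodineau, I. Gallagher, L. Saint-Raymond, The Brownian motion as the limit of a deterministic system of hard-spheres, \emph{Invent. Math.} 203 (2016).
\bibitem{BGSS} T. Bodineau, I. Gallagher, L. Saint-Raymond, S. Simonella, Long-time correlations for a hard-sphere gas at equilibrium, \emph{Comm. Pure Appl. Math.} 76 (2023).
\bibitem{BT} S. Bolotin, D. Treschev, Hill's formula, \emph{Russian Math. Surveys} 65 (2010).
\bibitem{DHM} Y. Deng, Z. Hani, X. Ma, Long time derivation of the Boltzmann equation from hard sphere dynamics, arXiv:2408.07818.
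\bibitem{DJW} Y. Deng, N. Jiang, Y. Wu, Long time derivation of the Boltzmann equation from dynamics of short-range potentials, arXiv:2611.20208.
\bibitem{DP} L. Desvillettes, M. Pulvirenti, The linear Boltzmann equation for long-range forces: a derivation from particle systems, \emph{Math. Models Methods Appl. Sci.} 9 (1999).
\bibitem{DL} V. Donnay, C. Liverani, Potentials on the two-torus for which the Hamiltonian flow is ergodic, \emph{Comm. Math. Phys.} 135 (1991).
\bibitem{ET} M. Egginton, F. Theil, Long range particle dynamics and the linear Boltzmann equation, arXiv:1712.04557.
\bibitem{GST} I. Gallagher, L. Saint-Raymond, B. Texier, \emph{From Newton to Boltzmann: hard spheres and short-range potentials}, EMS, 2013.
\bibitem{Ho} E. Hopf, Statistik der geod\"atischen Linien in Mannigfaltigkeiten negativer Kr\"ummung, \emph{Ber. Verh. S\"achs. Akad. Wiss. Leipzig} 91 (1939).
\bibitem{Ki} F. King, \emph{BBGKY hierarchy for positive potentials}, PhD thesis, Berkeley, 1975.
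\bibitem{Kn} A. Knauf, Ergodic and topological properties of Coulombic periodic potentials, \emph{Comm. Math. Phys.} 110 (1987).
\bibitem{Ku} T. G. Kurtz, Equivalence of stochastic equations and martingale problems, in \emph{Stochastic Analysis 2010}, Springer, 2011.
\bibitem{La} O. E. Lanford, Time evolution of large classical systems, \emph{Lecture Notes in Physics} 38, Springer, 1975.
\bibitem{LB1} C. Le Bihan, Long time validity of the linearized Boltzmann equation for hard spheres: a proof without billiard theory, arXiv:2212.04392.
\bibitem{LB2} C. Le Bihan, Long time validity of the linearized Boltzmann uncut-off and the linearized Landau equations from the Newton law, arXiv:2408.03597.
\bibitem{Ma} R. Ma\~n\'e, A proof of Pesin's formula, \emph{Ergodic Theory Dynam. Systems} 1 (1981).
\bibitem{OAI} OpenAI, The Boltzmann--Grad limit for stable radial potentials on regular kinetic intervals, preprint, github.com/openai/math, 2026.
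\bibitem{PSS} M. Pulvirenti, C. Saffirio, S. Simonella, On the validity of the Boltzmann equation for short range potentials, \emph{Rev. Math. Phys.} 26 (2014).
\bibitem{Ru} D. Ruelle, Differentiation of SRB states, \emph{Comm. Math. Phys.} 187 (1997).
\bibitem{Si} Ya. G. Sinai, Dynamical systems with elastic reflections, \emph{Russian Math. Surveys} 25 (1970).
\bibitem{Yo} Y. Yomdin, Volume growth and entropy, \emph{Israel J. Math.} 57 (1987).
\end{thebibliography}
\end{document}
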